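# Semistable resolutions of the Iwahori local models for $\mathrm{GL}_n$ and $\mathrm{GSp}_{2g}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct equivariant strictly semistable resolutions of the Iwahori local models for $\mathrm{GL}_n$, with any minuscule coweight, and for $\mathrm{GSp}_{2g}$. The construction consists of two explicit blow-ups. It works over any discrete valuation ring and needs no base extension. Consequently the Siegel modular variety with $\Gamma_0(p)$-level structure has a semistable model over $\mathbb Z_p$ for every genus and every prime. This was previously known for genus at most three.

## 1. Introduction

### 1.1. The problem

Let $O$ be a discrete valuation ring with uniformizer $\pi$, fraction field $K$ and residue field $\kappa$. Let $\alpha_i$ be the $n\times n$ diagonal matrix with $\pi$ in position $i$ and $1$ elsewhere. We consider the following projective $O$-schemes $M$, the *Iwahori local models* [dJ, RZ, PRS].

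* **Case A** ($\mathrm{GL}_n$; $0<r<n$; put $m=n$). The scheme $M$ parametrizes rank $r$ subbundles $F_0,\dots,F_n$ of $\mathcal O^n$ with $F_n=F_0$ and $\alpha_iF_{i-1}\subset F_i$.
* **Case C** ($\mathrm{GSp}_{2g}$; put $n=2g$ and $r=m=g$). The scheme $M$ parametrizes rank $g$ subbundles $F_0,\dots,F_g$ of $\mathcal O^g\oplus\mathcal O^g$ with $\alpha_iF_{i-1}\subset F_i$, such that $F_0$ and $F_g$ are Lagrangian for $\langle(x,y),(x',y')\rangle=x\cdot y'-y\cdot x'$.

The Iwahori group scheme $\mathcal G$, which is smooth with connected fibres, acts on $M$. Görtz proved that $M$ is flat [Gö1, Gö2]. These schemes model the singularities of unitary and Siegel Shimura varieties with Iwahori level.

Call a flat $O$-scheme of finite type *strictly semistable* if:

* it is regular, with smooth generic fibre and reduced special fibre;
* every nonempty scheme-theoretic intersection of $c$ distinct irreducible components of the special fibre is smooth over $\kappa$ and has codimension $c$.

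This property passes from $X$ to smooth $X$-schemes of finite type, and from $X\times\mathbb G_m^\nu$ to $X$.

**Problem.** Does $M$ have a $\mathcal G$-equivariant semistable resolution?

### 1.2. Previous results

For $r\in\{1,n-1\}$, the Drinfeld case, $M$ is already semistable. He, Pappas and Rapoport classified the semistable local models under mild hypotheses [HPR].

In Case C, semistable resolutions were found by de Jong for $g=2$ (see [Ge2]) and by Genestier for $g=3$ [Ge1]. In Case A, Görtz [Gö3] and Gora [Gor] treated $n\le5$, and Gora proposed a candidate in general. Faltings resolved the models attached to two-step lattice chains [Fa1]. He also constructed toroidal resolutions for $r\le3$ and for $g=3$ [Fa2].

Genestier's preprint [Ge2] proposed toroidal resolutions in general. It relies on a smoothness assertion for Lafforgue's compactifications that was later withdrawn outside small cases [La, erratum].

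Pappas conjectured that local models admit equivariant regular modifications with normal crossings special fibre [Pa]. Yang, Zachos and Zhao recently proved cases of this at maximal parahoric level [YZZ2]. Their paper [YZZ1] tabulates the known semistable and regular models. To my knowledge, the Problem was open for every $g\ge4$ and whenever $4\le r\le n-4$.

### 1.3. Results

For $1\le i\le m$ and $0\le k\le r$, let $I_{i,k}\subset\mathcal O_M$ be the ideal of $k\times k$ minors of the composite $F_0\to F_i$.

1. Let $W\to M$ be the blow-up of $\prod_{i,k} I_{i,k}$. On $W$ we have the invertible ideals $D_{i,k}=I_{i,k}I_{i,k-1}^{-1}$ for $k\ge1$.
2. Let $\widetilde M\to W$ be the blow-up of the product of all the ideals $D_{i,k}+D_{i',k'}$.

For a finite product of local models, use the ideals from all factors in step 1, and all pairs of the resulting ideals $D$ in step 2.

**Theorem A.** *In Cases A and C, the scheme $\widetilde M$ is strictly semistable over $O$. The morphism $\widetilde M\to M$ is projective, $\mathcal G$-equivariant, and an isomorphism on generic fibres. The same holds for finite products of these local models.*

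*For a single local model, no divisor is contracted. The special fibre of $\widetilde M$, like that of $M$, has $\binom nr$ components in Case A and $2^g$ in Case C.*

**Theorem B.**

1. *Let $g\ge1$, let $p$ be any prime, and let $N\ge3$ be prime to $p$. Let $\mathcal S/\mathbb Z_p$ be the Siegel moduli scheme of genus $g$ with Iwahori level at $p$ and full level $N$. There is a projective morphism $\widetilde{\mathcal S}\to\mathcal S$, an isomorphism on generic fibres, with $\widetilde{\mathcal S}$ strictly semistable over $\mathbb Z_p$.*
2. *The same holds, after a finite unramified base extension, for the Rapoport–Zink model of a PEL Shimura variety of type A or C with Iwahori level at an odd prime where the PEL datum is unramified.*

### 1.4. The idea

Our construction resembles one of Gallardo and Giansiracusa [GG]. Chow quotients of $(\mathbb P^d)^n$ by the full projective group are very singular. They replace that group by the non-reductive subgroup $G$ fixing a hyperplane pointwise, and the normalized quotient becomes smooth with normal crossings boundary. Their proof uses that $G$ is, projectively, open in a linear space. It describes limits of orbit closures by finitely many linear projections, one for each component of a tree of projective spaces [GG, §4].

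The same subgroup appears here. Resolving products of arbitrary matrices leads to Lafforgue's singular spaces. At Iwahori level, however, each map $F_{i-1}\to F_i$ has corank at most one. After a change of basis in its target, it therefore fixes a hyperplane pointwise. We let these transformations act one at a time.

The minors are then linear in the group coordinates, and their blow-up can be computed exactly (Lemma 3.1). Iterating gives toric singularities governed by Gelfand–Tsetlin patterns. The second blow-up resolves these by Stanley's triangulation of an order polytope [St].

No theorem of [GG] is used. The passage from local models to matrix equations follows Faltings [Fa1, Fa2]. Blowing up minors is the classical construction of complete collineations and complete quadrics. The interlacing of invariant factors is also classical; compare [Th].

## 2. Frames

Write $I_k(C)$ for the ideal of $k\times k$ minors of $C$, with $I_0(C)=(1)$. Let $X$ be a noetherian scheme with $r\times r$ matrices $A_1,\dots,A_m$, and put $C_i=A_i\cdots A_1$. The following definitions apply equally to a chain of maps of rank $r$ vector bundles.

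An $X$-scheme $T$ is *admissible* if $\det C_m$ is a nonzerodivisor on $T$. For any $X$-scheme $T$, let $T^{\rm adm}$ be the schematic closure of the open set where $\det C_m$ is invertible. It is admissible, and it has the same points as $T$ with values in admissible schemes.

A *frame* on an admissible $T$ is a family of functions $d_{i,k}$, for $1\le i\le m$ and $1\le k\le r$, such that
$$I_k(C_i)\mathcal O_T=(d_{i,1}\cdots d_{i,k}).$$
These functions divide $\det C_m$, so they are nonzerodivisors. Since $I_k\subset I_{k-1}$, giving a frame is the same as giving a generator of each $I_k(C_i)\mathcal O_T$.

Blow up $\prod I_k(C_i)$, and let $\widehat X$ be the torus torsor over this blow-up that parametrizes generators of these ideals. We call $\widehat X$ the *framed blow-up*. We use three standard facts.

* The scheme $\widehat X$ is admissible. For admissible $T$, the $X$-morphisms $T\to\widehat X$ are the frames on $T$. This is the universal property of blowing up.
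* Framed blow-ups and the operation $(-)^{\rm adm}$ commute with flat base change.
* By Yoneda's lemma, an admissible scheme is determined by its points with values in admissible schemes. We call these its *admissible points*.

**Lemma 2.1.** *Let $C$ be a matrix on $S$ with a frame $d_1,\dots,d_r$, and put $\Delta=\operatorname{diag}(d_1,\dots,d_r)$.*

1. *We have $d_k\mid d_{k+1}$. Zariski locally, $C=P\Delta Q$ with $P,Q$ invertible.*
2. *There is a smooth $S$-scheme whose admissible points are the pairs $(P,Q)\in\mathrm{GL}_r^2$ with $C=P\Delta Q$.*

*Proof.* (1) Work over a local ring. Some entry of $C/d_1$ is a unit, so row and column operations transform $C$ into $d_1(1\oplus C')$. Then $I_k(C)=d_1^kI_{k-1}(C')$, so the ideals of minors of $C'$ are again generated by nonzerodivisors. Apply induction and adjust the diagonal entries by units.

(2) Local solutions glue by their universal property, so we may assume $C=\Delta$. Then $Q$ determines $P$ by $P^{-1}=\Delta Q\Delta^{-1}$. This matrix is regular exactly when $Q_{kl}=(d_l/d_k)q_{kl}$ for all $k<l$, with $q_{kl}$ regular. Its determinant is $\det Q$. The required scheme is therefore the open set where $\det Q$ is invertible in the affine space with coordinates $q_{kl}$ for $k<l$ and $Q_{kl}$ for $k\ge l$. ∎

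A frame of a single matrix thus defines a morphism
$$c=(d_1,\ d_2/d_1,\ \dots,\ d_r/d_{r-1}):S\longrightarrow\mathbb A^r.\tag{2.1}$$

## 3. One transformation fixing a hyperplane

Let $\mathcal N\subset\mathrm{Mat}_{r,\mathbb Z}$ be the open subscheme of matrices of rank at least $r-1$.

**Lemma 3.1.** *Let $d_1\mid\dots\mid d_r$ be nonzerodivisors on a noetherian scheme $S$. Put $\Delta=\operatorname{diag}(d_k)$ and $u_k=d_{k+1}/d_k$. Let $\mathcal P$ be the framed blow-up of $S\times\mathcal N$ for the single matrix $A\Delta$, where $A$ is the universal matrix. Let $d'$ be its universal frame.*

*Then $a_k=d'_k/d_k$ for $k\le r$, and $b_k=d_{k+1}/d'_k$ for $k<r$, are regular functions. They define a smooth morphism*
$$\mathcal P\longrightarrow S':=\operatorname{Spec}_S\ \mathcal O_S[a_1,\dots,a_r,b_1,\dots,b_{r-1}]/(a_kb_k-u_k:\ k<r).$$

*Proof.* **Step 1: reduction to the group fixing a hyperplane.** The scheme $\mathcal N$ is covered by the open sets on which the minor omitting row $i$ and column $j$ is invertible. Fix one of them.

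Let $h$ be obtained from $A$ by replacing column $j$ with $e_i$. Then $h$ is invertible and $A=hA_0$, where
$$A_0e_l=e_l\quad(l\ne j),\qquad A_0e_j=se_j-\sum_{l\ne j}x_le_l .$$
Our open set is the product of a smooth scheme parametrizing $h$ and the affine space with coordinates $s$ and $x_l$, $l\ne j$. Multiplication by $h$ does not change ideals of minors, so we may discard the first factor. Put $x_j=1$.

**Step 2: the minors.** For a set $\Omega$ of $k$ columns, the coordinates of $\bigwedge_{l\in\Omega}A_0e_l$ generate the ideal $(s,\ x_l:l\notin\Omega)$. Indeed, if $j\notin\Omega$, both ideals are the unit ideal. If $j\in\Omega$, expand the wedge product. Hence
$$I_k(A_0\Delta)=\sum_{|\Omega|=k}\Big(\prod_{l\in\Omega}d_l\Big)(s,\ x_l:l\notin\Omega)=d_1\cdots d_k\,J_k,$$
where $J_r=(s)$ and, for $0\le k<r$,
$$J_k=\big(s;\quad x_l\ (l>k);\quad u_l\cdots u_k\,x_l\ (l\le k)\big).$$
For the second equality, note that among sets $\Omega$ avoiding $l$, the least divisible product comes from $\{1,\dots,k\}$ if $l>k$, and from $\{1,\dots,k+1\}\setminus\{l\}$ if $l\le k$.

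The generators show that
$$J_0=(1),\qquad J_k\subset J_{k-1},\qquad u_kJ_{k-1}\subset J_k\ \ (k<r),\qquad x_l\in J_{l-1}.\tag{3.1}$$
A frame $d'$ on an admissible scheme is the same as a choice of generators $y_k$ of the ideals $J_k$, with $y_0=1$. The correspondence is $d'_1\cdots d'_k=d_1\cdots d_k\,y_k$.

**Step 3: coordinates on the framed blow-up.** Given such generators, (3.1) yields regular functions
$$a_k=\frac{y_k}{y_{k-1}},\qquad b_k=\frac{u_ky_{k-1}}{y_k},\qquad \xi_l=\frac{x_l}{y_{l-1}},\qquad \eta=\frac{s}{y_r},\tag{3.2}$$
with $\eta$ a unit. These $a_k,b_k$ are the functions in the statement. We recover the original data by
$$y_k=a_1\cdots a_k,\qquad x_l=a_1\cdots a_{l-1}\xi_l,\qquad s=\eta\,a_1\cdots a_r.\tag{3.3}$$
Substituting (3.3) and $u_k=a_kb_k$ gives $J_k=y_kJ'_k$ for $1\le k<r$, where
$$J'_k=\big(\eta\,a_{k+1}\cdots a_r;\quad a_{k+1}\cdots a_{l-1}\xi_l\ (l>k);\quad b_l\cdots b_k\,\xi_l\ (l\le k)\big).$$
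Thus $y_k$ generates $J_k$ if and only if $J'_k=(1)$.

Let $\mathcal Q\subset S'\times\mathbb A^r_\xi\times\mathbb G_{m,\eta}$ be defined by the equation $a_1\cdots a_{j-1}\xi_j=1$ and the open conditions $J'_k=(1)$. The equation inverts $a_1\cdots a_{j-1}$ and eliminates $\xi_j$. So $\mathcal Q$ is open in $S'\times\mathbb A^{r-1}\times\mathbb G_m$, and is smooth over $S'$.

The algebra defining $S'$ is free over $\mathcal O_S$. Hence the $d_k$ and $u_k$ remain nonzerodivisors on $\mathcal Q$, and so do the $a_k$ for $k<r$. The polynomial variable $a_r$ is also a nonzerodivisor. Therefore $\mathcal Q$ is admissible via (3.3).

Formulas (3.2) and (3.3) are mutually inverse on admissible points. So $\mathcal Q$ is the framed blow-up over our chart. ∎

For example, take $r=2$, $j=1$ and $S=\mathbb A^1_{u_1}$. We are blowing up $(s,x_2,u_1)$. The fibre over $u_1=0$ is a blown-up plane with a $\mathbb P^2$ attached along its exceptional line. This is the basic degeneration in [GG].

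## 4. Chains and factorizations

Let $R_m$ be the subring of $\mathbb Z[z_{i,k}^{\pm1}:1\le i\le m,\ 1\le k\le r]$ generated by
$$\frac{z_{i,k}}{z_{i-1,k}}\quad(k\le r),\qquad \frac{z_{i-1,k+1}}{z_{i,k}}\quad(k<r),\qquad\text{where }z_{0,k}=1.\tag{4.1}$$
These ratios encode the Gelfand–Tsetlin interlacing inequalities. Put $\Gamma_m=\operatorname{Spec}R_m$.

The ring $R_m$ contains every $z_{i,k}$. In it we have $z_{i,k}\mid z_{i,k+1}$ and $z_{i,k}\mid z_{m,k}$. In particular, inverting $\prod_kz_{m,k}$ gives the whole Laurent ring. The last row $z_{m,\bullet}$ defines a morphism $\Gamma_m\to\mathbb A^r$ as in (2.1).

**Proposition 4.1.** *Let $Y_m$ be the framed blow-up of $\mathcal N^m$ for its universal chain. Then $z_{i,k}\mapsto d_{i,k}$ defines a smooth morphism $Y_m\to\Gamma_m$.*

*Proof.* We use induction on $m$. For $m=0$ both schemes are $\operatorname{Spec}\mathbb Z$; we take $C_0=1$ and $d_{0,k}=1$.

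Comparing admissible points shows that $Y_m$ is the framed blow-up of $Y_{m-1}\times\mathcal N$ for the matrix $A_mC_{m-1}$. Locally on $Y_{m-1}$, write $C_{m-1}=P\Delta Q$ by Lemma 2.1. The substitution $A_m\mapsto A_mP$ is an automorphism of $\mathcal N$ over this open set, and $Q$ does not affect ideals of minors.

By Lemma 3.1 and the inductive hypothesis, $Y_m$ is smooth over the spectrum of
$$R'=R_{m-1}[a_1,\dots,a_r,b_1,\dots,b_{r-1}]\big/\big(a_kb_k-z_{m-1,k+1}/z_{m-1,k}\big).$$
This ring is free over $R_{m-1}$, so it embeds in its localization
$$\mathbb Z[z_{i,k}^{\pm1}:i<m]\,[a_1^{\pm1},\dots,a_{r-1}^{\pm1},a_r].$$
Setting $z_{m,k}=a_kz_{m-1,k}$ identifies $R'$ with $R_m$. ∎

Next we prescribe the product of the chain. For a matrix $C$ on a noetherian scheme $S$, put
$$\operatorname{Fac}_m(S,C)=\{A_m\cdots A_1=C\}\subset S\times\mathcal N^m.$$
Suppose $C$ has a frame $d$. Let $\Phi(S,C,d)$ be the subtorsor of the framed blow-up of $\operatorname{Fac}_m(S,C)$ defined by $d_{m,k}=d_k$. Its admissible points are the factorizations of $C$ together with a frame whose last row is $d$.

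**Proposition 4.2.** *The natural morphism $\Phi(S,C,d)\to(S\times_{\mathbb A^r}\Gamma_m)^{\rm adm}$ is smooth.*

*Proof.* The statement is local on $S$. By Lemma 2.1(1), after absorbing invertible matrices into $A_1$ and $A_m$, we may assume $C=\Delta$. Let $Y^+\to Y_m$ be the smooth scheme of Lemma 2.1(2) for the matrix $C_m$.

Take an admissible point of $\Phi=\Phi(S,C,d)$ and a pair $(P,Q)\in\mathrm{GL}_r^2$. Multiply $A_1$ on the right by $Q$, and $A_m$ on the left by $P$. The new chain has the same frame, and its product is $P\Delta Q$. Together with $(P,Q)$, it is a point of $S\times_{\mathbb A^r}Y^+$.

This operation is reversible, so
$$\Phi\times\mathrm{GL}_r^2\ \cong\ (S\times_{\mathbb A^r}Y^+)^{\rm adm}.$$
By Proposition 4.1, $Y^+\to\Gamma_m$ is smooth. Hence the right side is smooth over $(S\times_{\mathbb A^r}\Gamma_m)^{\rm adm}$. That morphism factors through $\Phi$, and smoothness can be checked on a smooth cover of the source. ∎

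## 5. The second blow-up

Let $\Pi$ be a finite set. By a *Hibi algebra* (compare [Hi]) we mean an $O$-subalgebra $H\subset K[z_p^{\pm1}:p\in\Pi]$ such that:

* $H$ is generated by some ratios of elements of $\{1,\pi\}\cup\{z_p:p\in\Pi\}$;
* $H$ contains $z_p$ and $\pi/z_p$ for every $p$.

**Lemma 5.1.** *The blow-up of $\operatorname{Spec}H$ in $\prod_{p,q}(z_p,z_q)$ is strictly semistable.*

*Proof.* The blow-up is covered by the spectra of rings $H'$ obtained by adjoining, for each pair $p,q$, at least one of $z_p/z_q$ and $z_q/z_p$. In $H'$, divisibility totally preorders the $z_p$. Number them so that
$$1=z_0\mid z_1\mid\dots\mid z_\nu\mid z_{\nu+1}=\pi,$$
and put $t_j=z_{j+1}/z_j$. Then $H'$ contains the ring
$$H''=O[t_0,\dots,t_\nu]/(t_0\cdots t_\nu-\pi).$$
Each generator $z_j/z_l$ of $H'$ is a product of some of the $t$'s, or the inverse of such a product. So $\operatorname{Spec}H'$ is open in the strictly semistable scheme $\operatorname{Spec}H''$. ∎

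The two blow-ups of §1.3 use only chains of vector bundles. They therefore define $\widetilde X\to W\to X$ for any $O$-scheme $X$ of finite type carrying finitely many chains shaped like those of Cases A and C.

Let $\Pi$ index the ideals $D_{i,k}$ of all the chains, omitting the ideals $D_{n,k}=(\pi)$ in Case A. Let $W^\dagger\to W$ be the torus torsor of generators $d_p$ of $D_p$, for $p\in\Pi$. Consider the following condition, for a Hibi algebra $H$.

> $(*)$ The assignment $z_p\mapsto d_p$ defines a smooth morphism $W^\dagger\to\operatorname{Spec}H$.

For fixed $H$, this condition is local on $X$ in the smooth topology. Indeed, blow-ups commute with flat base change, while $O$-flatness, divisibility and smoothness can all be checked on a smooth cover.

**Corollary 5.2.** *If $(*)$ holds, then $\widetilde X$ is strictly semistable.*

*Proof.* Since $\pi\in D_p$, the omitted ideals contribute only invertible factors to the second blow-up. By flat base change, $\widetilde X\times_WW^\dagger$ is smooth over the blow-up in Lemma 5.1, and so is strictly semistable. Zariski locally on $\widetilde X$, it is $\widetilde X\times\mathbb G_m^\Pi$. ∎

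It remains to verify $(*)$ for the local models. Let $M^\square\to M$ be the smooth cover parametrizing bases of the $F_i$. In Case A we use the same basis for $F_n$ and $F_0$. On $M^\square$, write $A_i$ for the matrix of $F_{i-1}\to F_i$. At each point its kernel lies in the kernel of $\alpha_i$, so $A_i\in\mathcal N$.

## 6. The linear local model

**Proposition 6.1.** *In Case A, $M$ satisfies $(*)$.*

*Proof.* Let $Z\subset\mathcal N^n_O$ be defined by requiring all cyclic rotations of the product $A_n\cdots A_1$ to equal $\pi$. A point of $M^\square$ is a point of $Z$ together with $n\times r$ matrices $X_i$, $i\in\mathbb Z/n$, of rank $r$ everywhere, such that
$$X_iA_i=\alpha_iX_{i-1}.$$
For the $a$-th rows $X_i^{(a)}$, these equations read
$$X_i^{(a)}A_i=X_{i-1}^{(a)}\quad(i\ne a),\qquad X_a^{(a)}A_a=\pi X_{a-1}^{(a)}.\tag{6.1}$$
The first equations determine all the $X_i^{(a)}$ from $\epsilon_a:=X_{a-1}^{(a)}$, by going backwards round the cycle. The last equation then follows from a cyclic relation on $Z$. Hence $M^\square$ is open in $Z\times\mathbb A^{nr}$, and $M^\square\to Z$ is smooth.

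On an admissible scheme, all cyclic rotations of the product become conjugate after inverting the determinant. So $Z$ and $\operatorname{Fac}_n(\operatorname{Spec}O,\pi\cdot1)$ have the same admissible points. Give $\pi\cdot1$ the frame $d=(\pi,\dots,\pi)$. Flat base change and Proposition 4.2 give smooth morphisms
$$W^\dagger\times_MM^\square\longrightarrow\Phi(\operatorname{Spec}O,\pi\cdot1,d)\longrightarrow(\operatorname{Spec}O\times_{\mathbb A^r}\Gamma_n)^{\rm adm}.$$

The last scheme is the spectrum of the $O$-subalgebra of $K[z_{i,k}^{\pm1}:i<n]$ generated by (4.1), with $z_{n,k}=\pi$. Since $z_{i,k}\mid z_{n,k}$, this is a Hibi algebra. ∎

## 7. The symplectic local model

Put $\alpha=\alpha_g\cdots\alpha_1=\operatorname{diag}(\pi1_g,1_g)$ and $\beta=\operatorname{diag}(1_g,\pi1_g)$. Let $L$ parametrize pairs of Lagrangians $(F_0,F_g)$ with $\alpha F_0\subset F_g$.

Since $\langle\beta w,v\rangle=\langle w,\alpha v\rangle$, we also have $\beta F_g\subset F_0$. Write $C:F_0\to F_g$ and $B:F_g\to F_0$ for the induced maps, so that $BC=CB=\pi$.

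### 7.1. The two-step model

The next two lemmas are essentially known from [CN, Fa1]. We prove them in the form needed here, including residue characteristic $2$.

**Lemma 7.1.** *For the scheme $\mathrm{Sym}_g$ of symmetric matrices over $\mathbb Z$, the morphism $c:\widehat{\mathrm{Sym}}_g\to\mathbb A^g$ of (2.1) is smooth.*

*Proof.* We use induction on $g$, the case $g=0$ being trivial. For a framed symmetric matrix write $C=c_1C'$, where $C'$ vanishes nowhere. Locally, $C'$ has an invertible principal block of size $\rho\in\{1,2\}$. Indeed, if all diagonal entries vanish at a point, a nonzero off-diagonal entry gives such a block of size two.

Taking the Schur complement $C''$ identifies this open set of matrices $C'$ with $V_\rho\times\mathrm{Sym}_{g-\rho}$. Here $V_\rho$ is the smooth scheme recording the invertible block and the off-diagonal block. We have $I_k(C')=(1)$ for $k\le\rho$, and $I_{\rho+k}(C')=I_k(C'')$.

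A frame of $C$ with $d_1=c_1$ therefore amounts to units $c_2,\dots,c_\rho$ and a frame $d''_k=d_{\rho+k}/d_\rho$ of $C''$. The corresponding open set of $\widehat{\mathrm{Sym}}_g$ is
$$\mathbb A^1\times\mathbb G_m^{\rho-1}\times V_\rho\times\widehat{\mathrm{Sym}}_{g-\rho}.$$
On it, $c=(c_1,\dots,c_\rho,c'')$, which is smooth by induction. ∎

Let $\widehat L$ be the framed blow-up of $L$ for $C$. Lemma 2.1 and $CB=\pi$ give $d_g\mid\pi$ on $\widehat L$. So (2.1), together with $c_{g+1}=\pi/d_g$, defines a morphism
$$\widehat L\longrightarrow\Sigma:=\operatorname{Spec}O[c_1,\dots,c_{g+1}]/(c_1\cdots c_{g+1}-\pi).$$

**Lemma 7.2.** *This morphism is smooth.*

*Proof.* Let $U\subset L$ be the open set where $F_0$ projects isomorphically to the first summand $\mathcal O^g$, and $F_g$ to the second. There the two bundles are spanned by the columns of $\binom1C$ and $\binom B1$. Thus
$$U=\{(C,B)\in\mathrm{Sym}_{g,O}^2:\ BC=\pi\}.$$
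For a framed symmetric $C$, the matrix $B=\pi C^{-1}$ is symmetric, and it is regular exactly when $d_g\mid\pi$. So $\widehat U$ has the same admissible points as $\widehat{\mathrm{Sym}}_g\times_{\mathbb A^g}\Sigma$. By Lemma 7.1 the latter scheme is smooth over $\Sigma$. It is therefore admissible, and equals $\widehat U$.

For symmetric matrices $\sigma,\sigma'$ over $O$, consider the pairs of symplectic matrices
$$\left(\begin{pmatrix}1&\sigma\\0&1\end{pmatrix},\begin{pmatrix}1&\pi\sigma\\0&1\end{pmatrix}\right),\qquad\left(\begin{pmatrix}1&0\\\pi\sigma'&1\end{pmatrix},\begin{pmatrix}1&0\\\sigma'&1\end{pmatrix}\right).$$
Each pair $(\gamma_0,\gamma_g)$ satisfies $\gamma_g\alpha=\alpha\gamma_0$. It therefore acts on $L$ and preserves the ideals $I_k(C)$. It suffices to show that the translates of $U$ cover $L$. Since $L$ is proper, it suffices to cover the special fibre. There the first pair moves only $F_0$, and the second moves only $F_g$.

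Let the columns of $\binom E{E'}$ span a Lagrangian over a field. Every Lagrangian is transverse to some coordinate Lagrangian. Hence the multilinear polynomial $\det(E+\operatorname{diag}(s_1,\dots,s_g)E')$ has a nonzero coefficient. It is therefore nonzero at some point of $\{0,1\}^g$. This gives a $\sigma$ that puts $F_0$ in the required position. The same argument gives $\sigma'$ for $F_g$. ∎

### 7.2. Inserting the intermediate bundles

Let $L^\square\to L$ parametrize bases of $F_0$ and $F_g$. Let $Z\subset(\mathcal N^g\times\mathrm{Mat}_g)_O$ now parametrize tuples $(A_1,\dots,A_g,B)$ for which all cyclic rotations of $BA_g\cdots A_1$ equal $\pi$. Let $V\subset L^\square\times_O Z$ be the closed subscheme where the two matrices $B$ agree and $C=A_g\cdots A_1$.

For $h\in\mathrm{GL}_g$, the symplectic matrix $\tilde h=\operatorname{diag}(h,h^{-\mathsf T})$ commutes with $\alpha$ and $\beta$. Transporting bases by $\tilde h$, we obtain
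$$\Psi:\mathrm{GL}_g\times M^\square\longrightarrow V,\qquad(h,F_\bullet)\longmapsto(\tilde hF_0,\ \tilde hF_g;\ A_1,\dots,A_g,B).$$

**Lemma 7.3.** *The morphism $\Psi$ is smooth.*

*Proof.* The inclusions of the $F_i$ are $2g\times g$ matrices $X_i$ satisfying $X_iA_i=\alpha_iX_{i-1}$ and $X_0B=\beta X_g$. Apply the row-by-row argument of (6.1) to this cycle of length $g+1$. Over $Z$, the solutions are freely parametrized by:

* the row $\epsilon_a=X_{a-1}^{(a)}$, for each $1\le a\le g$;
* the lower $g\times g$ block $\phi$ of $X_g$.

Let $E=E(\epsilon)$ be the matrix with rows $\epsilon_aA_{a-1}\cdots A_1$. Then
$$X_0=\binom{E}{\phi C},\qquad X_g=\binom{EB}{\phi}.\tag{7.1}$$
So $M^\square$ is the locus in $Z\times\{(\epsilon,\phi)\}$ where all $X_i$ have rank $g$ and the two matrices (7.1) have isotropic images.

The same argument applies to the cycle $(C,B)$ of length two. It identifies $V$ with the locus in $Z\times\{(E,\phi)\}$ where the matrices (7.1) have rank $g$ and isotropic images.

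These last conditions are invariant under $\tilde h$. Thus $\Psi$ is obtained, by base change to $V$ and restriction to an open set, from
$$\Psi_0:Z\times\mathrm{GL}_g\times\mathrm{Mat}_g^2\to Z\times\mathrm{Mat}_g^2,\qquad(h,\epsilon,\phi)\mapsto\big(hE(\epsilon),\ h^{-\mathsf T}\phi\big).$$
Both sides are smooth over $Z$. It suffices to show that the differential relative to $Z$ is surjective wherever $X_0$ has rank $g$. By equivariance we may take $h=1$. The differential is then
$$(\dot h,\dot\epsilon,\dot\phi)\longmapsto\big(\dot hE+E(\dot\epsilon),\ \dot\phi-\dot h^{\mathsf T}\phi\big).$$

For any $g\times g$ matrix $\Theta$ with rows $\Theta_a$, choose $\dot\epsilon_a=\Theta_a\phi A_g\cdots A_a$. The first component becomes
$$\dot hE+\Theta\phi C=(\dot h\ \ \Theta)\,X_0 .$$
This is arbitrary, because $X_0$ has rank $g$. The choice of $\dot\phi$ then makes the second component arbitrary. ∎

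**Proposition 7.4.** *In Case C, $M$ satisfies $(*)$.*

*Proof.* The morphism $\Psi$ preserves the chain $A_\bullet$. By Lemma 7.3 and smooth locality, it suffices to prove $(*)$ for $V$.

As in §6, the cyclic relations follow from $BC=\pi$ on admissible schemes. So $V$ has the same admissible points as $\operatorname{Fac}_g(L^\square,C)$. Put $S=\widehat L\times_LL^\square$, with its universal frame $d$. Then $\widehat V=\Phi(S,C,d)$. Proposition 4.2 and Lemma 7.2 give smooth morphisms
$$\widehat V\longrightarrow(S\times_{\mathbb A^g}\Gamma_g)^{\rm adm}\longrightarrow(\Sigma\times_{\mathbb A^g}\Gamma_g)^{\rm adm}.$$

The ring of $\Sigma\times_{\mathbb A^g}\Gamma_g$ is $(R_g\otimes O)[c_{g+1}]/(c_{g+1}z_{g,g}-\pi)$. Inverting $\prod_kz_{g,k}$ gives $O[z_{i,k}^{\pm1}]$. So the last scheme is the spectrum of the subalgebra generated by (4.1) and $\pi/z_{g,g}$. Since $z_{i,k}\mid z_{g,k}\mid z_{g,g}$, this is a Hibi algebra. ∎

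## 8. Proofs of the theorems

*Proof of Theorem A.* Strict semistability follows from Propositions 6.1 and 7.4 and Corollary 5.2.

For a product of local models, $W^\dagger$ is the product of the schemes $W^\dagger$ of the factors, by flat base change. A tensor product of Hibi algebras is $O$-flat. It therefore embeds in the Laurent ring on the disjoint union of the index sets, and is again a Hibi algebra. So $(*)$ holds for products as well.

The centres of both blow-ups are defined by the $\mathcal G$-equivariant chain $F_\bullet$. As $\mathcal G$ is flat, its action lifts. On the generic fibre every map $F_0\to F_i$ is an isomorphism, so both centres are empty there.

Finally, let $M$ be a single local model, and put $e=\binom nr$ or $e=2^g$ according to the case. The special fibre $M_\kappa$ has $e$ irreducible components [KR, Gö1, Gö2]. Since $M$ is flat, $\widetilde M\to M$ is surjective, so each of them is dominated by a component of $\widetilde M_\kappa$. It remains to show that $\widetilde M_\kappa$ has at most $e$ components. For this we may assume that $O$ is strictly henselian.

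Every $O$-point of the semistable scheme $\widetilde M$ meets exactly one component. By Hensel's lemma, every component is met by some $O$-point. The connected group $\mathcal G_\kappa$ preserves each component. So the number of components is at most the number of $\mathcal G(O)$-orbits on $\widetilde M(O)=M(K)$.

Now $M(K)$ is the set of $O$-points of a Grassmannian or a Lagrangian Grassmannian, and $\mathcal G(O)$ is the preimage of a Borel subgroup under reduction modulo $\pi$. By the Bruhat decomposition and Hensel's lemma, there are exactly $e$ orbits. ∎

*Proof of Theorem B.* (1) The scheme $\mathcal S$ carries a universal chain $\mathcal A_0\to\dots\to\mathcal A_g$ of isogenies of degree $p$. This gives a chain of Hodge bundles $\omega_{\mathcal A_g}\to\dots\to\omega_{\mathcal A_0}$.

We use de Jong's local model theorem [dJ] (see also [RZ, PRS]). It states that, étale locally, $\mathcal S$ has an étale morphism to the local model $M$ of Case C under which $F_\bullet$ pulls back to this chain.

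Condition $(*)$ is smooth-local, so it holds for $\mathcal S$. Apply the two blow-ups to the chain of Hodge bundles and use Corollary 5.2. The isogenies are étale in characteristic zero, so the generic fibre is unchanged.

(2) By [RZ], the integral model has a torsor under the automorphism group of its lattice chain, with a smooth equivariant morphism to the local model. After a finite unramified extension, that local model is a product of the models in Cases A and C [Gö1, Gö2]. The equivariant chains $F_\bullet$ of the factors descend along the torsor. Condition $(*)$ holds for the product, and hence for the integral model. Corollary 5.2 applies again. ∎

**Scope.** Every parahoric local model for $\mathrm{GL}_n$ or $\mathrm{GSp}_{2g}$ is dominated by the Iwahori one, so it too has a semistable resolution. That resolution is only asserted to be Iwahori-equivariant. We make no claim about Shimura varieties at other parahoric levels, or about compactifications.

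## References

[CN] C.-L. Chai, P. Norman, *Singularities of the $\Gamma_0(p)$-level structure*, J. Algebraic Geom. 1 (1992).

[dJ] A. J. de Jong, *The moduli spaces of principally polarized abelian varieties with $\Gamma_0(p)$-level structure*, J. Algebraic Geom. 2 (1993).

[Fa1] G. Faltings, *Explicit resolution of local singularities of moduli-spaces*, J. reine angew. Math. 483 (1997).

[Fa2] G. Faltings, *Toroidal resolutions for some matrix singularities*, in Moduli of Abelian Varieties, Progr. Math. 195 (2001).

[GG] P. Gallardo, N. Giansiracusa, *Modular interpretation of a non-reductive Chow quotient*, arXiv:1509.03608.

[Ge1] A. Genestier, *Un modèle semi-stable de la variété de Siegel de genre 3 avec structures de niveau de type $\Gamma_0(p)$*, Compositio Math. 123 (2000).

[Ge2] A. Genestier, *A toroidal resolution for the bad reduction of some Shimura varieties*, arXiv:math/9912054.

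[Gor] F. Gora, *Local models, Mustafin varieties and semi-stable resolutions*, arXiv:1912.12492.

[Gö1] U. Görtz, *On the flatness of models of certain Shimura varieties of PEL-type*, Math. Ann. 321 (2001).

[Gö2] U. Görtz, *On the flatness of local models for the symplectic group*, Adv. Math. 176 (2003).

[Gö3] U. Görtz, *Computing the alternating trace of Frobenius on the sheaves of nearby cycles on local models for $GL_4$ and $GL_5$*, J. Algebra 278 (2004).

[HPR] X. He, G. Pappas, M. Rapoport, *Good and semi-stable reductions of Shimura varieties*, arXiv:1804.09615.

[Hi] T. Hibi, *Distributive lattices, affine semigroup rings and algebras with straightening laws*, Adv. Stud. Pure Math. 11 (1987).

[KR] R. Kottwitz, M. Rapoport, *Minuscule alcoves for $GL_n$ and $GSp_{2n}$*, Manuscripta Math. 102 (2000).

[La] L. Lafforgue, *Pavages des simplexes, schémas de graphes recollés et compactification des $\mathrm{PGL}_r^{n+1}/\mathrm{PGL}_r$*, Invent. Math. 136 (1999); erratum, 145 (2001).

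[Pa] G. Pappas, *Arithmetic models for Shimura varieties*, Proc. ICM 2018.

[PRS] G. Pappas, M. Rapoport, B. Smithling, *Local models of Shimura varieties, I. Geometry and combinatorics*, arXiv:1011.5551.

[RZ] M. Rapoport, Th. Zink, *Period Spaces for $p$-divisible Groups*, Ann. of Math. Stud. 141 (1996).

[St] R. Stanley, *Two poset polytopes*, Discrete Comput. Geom. 1 (1986).

[Th] R. C. Thompson, *Interlacing inequalities for invariant factors*, Linear Algebra Appl. 24 (1979).

[YZZ1] J. Yang, I. Zachos, Z. Zhao, *On semi-stable integral models for Shimura varieties*, arXiv:2608.07105.

[YZZ2] J. Yang, I. Zachos, Z. Zhao, *Regular integral models of Shimura varieties and a conjecture of Pappas*, arXiv:2610.09475.
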